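\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\qed}{\hfill\rule{6pt}{6pt}\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\cK{\mathcal{K}}
\def\sF{\mathsf{F}}
\def\sP{\mathsf{P}}
\def\sQ{\mathsf{Q}}
\def\sK{\mathsf{K}}
\def\la{\langle}
\def\ra{\rangle}
\def\ot{\otimes}
\def\ep{\epsilon}
\def\ub{\underline{\beta}}
\def\Im{\mathrm{Im}\,}
\def\Re{\mathrm{Re}\,}

\title{The Level One Current Algebra of the $SU(2)$-Invariant Thirring Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We derive the level one $su(2)$ Wess-Zumino-Witten current algebra from the $S$-matrix of the $SU(2)$-invariant Thirring model. The form factors of the currents define tempered Wightman fields, whose restrictions to a light ray satisfy the relations of $\widehat{sl_2}$ at level one. Under their action the space of chiral local operators is the basic representation $V(\Lambda_0)$, and the space of states with an even number of kinks is its completion. At short distances all correlation functions of chiral and anti-chiral operators converge to those of the conformal theory. In particular the form factor sum rules $k=1$ and $c=1$ hold.
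\end{abstract}

\section{Introduction}
The $SU(2)$-invariant Thirring model (ITM) is believed to be a massive field theory whose ultraviolet limit is the level one $su(2)$ Wess-Zumino-Witten (WZW) model. In the form factor bootstrap it is specified by its $S$-matrix alone, so the conformal theory is something to be derived. Nakayashiki \cite{N} found the character of the basic representation $V(\Lambda_0)$ of $\widehat{sl_2}$ by counting form factors. In this paper we construct the representation itself, with the currents of the massive model as generators.

Let $V=\C v_+\oplus\C v_-$, let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices and $\sP$ the permutation on $V\ot V$. The $S$-matrix is
\[
S(\beta)=S_0(\beta)\frac{\beta-\pi i\sP}{\beta-\pi i},\qquad
S_0(\beta)=\frac{\Gamma(\frac12+\frac{\beta}{2\pi i})\Gamma(-\frac{\beta}{2\pi i})}{\Gamma(\frac12-\frac{\beta}{2\pi i})\Gamma(\frac{\beta}{2\pi i})}.
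\]
The form factors of a local operator are $V^{\ot n}$-valued functions $\sF_n$, $n$ even, subject to
\begin{align}
&\sP_{j,j+1}S_{j,j+1}(\beta_j-\beta_{j+1})\sF_n(\beta_1,\dots,\beta_n)=\sF_n(\dots,\beta_{j+1},\beta_j,\dots),\label{ax1}\\
&\sP_{n-1,n}\cdots\sP_{1,2}\,\sF_n(\beta_1-2\pi i,\beta_2,\dots,\beta_n)=(-1)^{n/2}\sF_n(\beta_2,\dots,\beta_n,\beta_1),\label{ax2}\\
&2\pi i\,\mathrm{res}_{\beta_n=\beta_{n-1}+\pi i}\,\sF_n=\big(1+(-1)^{n/2}S_{n-1,n-2}\cdots S_{n-1,1}\big)\sF_{n-2}\ot\mathbf{e}_0.\label{ax3}
\end{align}
Here $S_{jl}=S_{jl}(\beta_j-\beta_l)$, $\mathbf{e}_0=v_+\ot v_--v_-\ot v_+$, and the only poles in $0\le\Im\beta_n\le2\pi$ are the simple ones at $\beta_j+\pi i$ \cite{S,NT}.

We call a local operator chiral if it is bounded by a power of the light-like momentum $P=\sum_je^{\beta_j}$. We prove that the currents $J^b$ are chiral, and that on the light ray they satisfy
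\begin{equation}\label{km}
[J^b(u),J^c(w)]=i\ep^{bcd}J^d(uw)+\frac{ik}{4\pi}\delta^{bc}\int uw'
\end{equation}
with $k=1$. The chiral operators form the module $V(\Lambda_0)$, and the currents on a single light ray create every state with an even number of kinks (Theorem \ref{main}). In two dimensions we obtain a Wightman theory with a mass gap, whose short distance limit consists of the chiral and anti-chiral algebras of the WZW model (Theorem \ref{uv}).

We do not estimate the integrals which represent the form factors. The proof rests on two inequalities which express the positivity of the energy of the XXZ chain. They are uniform in the anisotropy, and therefore pass to the limit in which the spinons of the chain become the kinks of the ITM (Theorem \ref{exist}). The first bounds the current by $P$, and leads to (\ref{km}) with some $k>0$. The second gives $k\le\sqrt2$. By unitarity $k$ is an integer, so $k=1$.

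Let us compare with earlier work. The form factors of the currents are due to Kirillov and Smirnov, who also discussed their commutators, treating the sums over intermediate states formally \cite{KS,S}. The description of the chiral WZW model by kinks was proposed in \cite{ZZ}, and its form factor version is used in \cite{MS}. The results of \cite{N,JMMT} on the operator content are algebraic: they concern towers of polynomials, and the currents do not act there. Kozlowski \cite{Ko} proved the convergence of space-like two-point functions in the sinh-Gordon model, with bounds that are not uniform at short distance. The operator algebraic approach supplies wedge-local fields for non-diagonal $S$-matrices \cite{LS,AL}, and we use them. The question whether the light ray algebras of a factorizing model are non-trivial was raised in \cite{BLM}. On the lattice, the six-vertex height function at the $SU(2)$ point has recently been shown to converge to the free field \cite{DKLM}. We do not use that result.

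Several of our tools are borrowed. The description of the XXZ chain by vertex operators is that of \cite{DFJMN,JM}, and its relation to creation and annihilation operators appears in \cite{Mi}. The shift of the chain is an endomorphism of the type studied in \cite{LW}. The first inequality uses the twist of \cite{LSM}. The second is the first moment sum rule, in which the number of spinons appears as a weight; this was also observed in \cite{MO}. The derivation of (\ref{km}) from locality follows the argument of L\"uscher and Mack for the stress tensor.

The paper is organized as follows. In section 2 we turn form factors into operators and prove a uniqueness statement. The main theorem is stated and proved in section 3, assuming Theorem \ref{exist}. That theorem is proved in section 4. Section 5 treats the anti-chiral operators and the short distance limit. The properties of vertex operators that we need are collected in Appendix A.

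\section{Space of form factors}
\subsection{Fock space}
Set $\check S(\beta)=\sigma^3_1\sP S(\beta)\sigma^3_1$. This change of signs produces a unitary solution of the Yang-Baxter equation which is bounded and holomorphic for $0\le\Im\beta\le\pi$, and crossing symmetric with the conjugation matrix $\sigma^1$. By Stirling's formula
\begin{equation}\label{Sinf}
\sP\check S(\beta)=\mp i\,\sigma^3\ot\sigma^3+O(1/\beta),\qquad\beta\to\pm\infty.
\end{equation}
The symmetric group acts unitarily on $L^2(\R^n,V^{\ot n})$ by
\[
(s_j\Xi)(\beta_1,\dots,\beta_n)=\check S_{j,j+1}(\beta_{j+1}-\beta_j)\,\Xi(\dots,\beta_{j+1},\beta_j,\dots).
\]
Let $\Pi$ be the symmetrizer, $\cH_n$ its image, $\cH=\oplus_n\cH_n$ and $\Omega=1\in\cH_0$. We write $N$ for the particle number and $\cH^{ev}$ for the sum over even $n$. Inner products are linear in the second argument.

Put $\Sigma=\prod_j(\sigma^3_j)^{n-j}$ on $V^{\ot n}$. Then $\Xi\in\cH_n$ means that $\Sigma\Xi$ satisfies (\ref{ax1}). So $SU(2)$ acts on $\cH$ by $U(g)=\Sigma g^{\ot n}\Sigma$. Its generators are denoted by $Q^b$, with $Q^3=\frac12\sum\sigma^3_j$. The light-like momenta are $P=\sum e^{\beta_j}$ and $\bar P=\sum e^{-\beta_j}$. The boost $B_t$ adds $t$ to all arguments.

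Let $\cD\subset\cH$ consist of the vectors with finitely many components, each square integrable against every weight $e^{c\sum|\beta_j|}$. Its dual $\cD'$ consists of the sequences in which each component is square integrable against some such weight. Let $\cC=\bigcap_rD(P^r)$ with its Fr\'echet topology. Then $\cD\subset\cC\subset\cH\subset\cC'\subset\cD'$.

For $\Xi\in\cH_n$ set
\[
z^\dagger(f)\Xi=\sqrt{n+1}\,\Pi(f\ot\Xi),\qquad z'^\dagger(f)\Xi=\sqrt{n+1}\,\Pi(\Xi\ot f),
\]
and let $z(f),z'(f)$ be the adjoints. The Schwarz inequality gives
\begin{equation}\label{ann}
\|z(f)\Xi\|,\ \|z'(f)\Xi\|\le\|e^{-\beta/2}f\|\,\|P^{1/2}\Xi\|.
\end{equation}
Suppose that $|\Upsilon(\beta_0,\dots,\beta_n)|\le\mu(\beta_0,\dots,\beta_n)$, with $\mu$ symmetric in $\beta_1,\dots,\beta_n$. The Schwarz inequality with the weights $e^{\beta_j}$, $0\le j\le n$, gives
\begin{equation}\label{cre}
\|\sqrt{n+1}\,\Pi\Upsilon\|^2\le\int\Big(1+\sum_{j=1}^ne^{\beta_j-\beta_0}\Big)\mu^2.
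\end{equation}

Let $\cE_\pm$ be the space of smooth $V$-valued functions on $0\le\pm\Im\beta\le\pi$, holomorphic inside, all of whose derivatives decay faster than any exponential. Let $\cE$ consist of the entire functions with such decay in every horizontal strip. Convolution with Gaussians shows that $\cE$ is dense in $\cE_\pm$. Define
\begin{align*}
\phi(f)&=z^\dagger(f)+z(f^*),&f^*(\beta)&=\sigma^1\overline{f(\bar\beta+\pi i)},&f&\in\cE_+,\\
\phi'(f)&=z'^\dagger(f)+z'(f^\flat),&f^\flat(\beta)&=\sigma^1\overline{f(\bar\beta-\pi i)},&f&\in\cE_-.
\end{align*}
These operators act on $\cD$ and $\cD'$, and by (\ref{ann}), (\ref{cre}) also on $\cC$ and $\cC'$. We quote the following from \cite{LS,AL}.

\medskip\noindent
{\bf (W)} {\it The operators $\phi(f)$, $f\in\cE_+$, commute with the $\phi'(f')$, $f'\in\cE_-$. The Hermitian ones are essentially self-adjoint on the finite particle vectors. If $\mathcal M$ is the von Neumann algebra generated by the unitaries $e^{i\phi(f)}$, then its commutant $\mathcal M'$ is generated by the $e^{i\phi'(f')}$.}
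\medskip

Let $\cP$ be the algebra generated by $1$ and the $\phi(f)$, $f\in\cE$. The top component of $\phi(f_1)\cdots\phi(f_n)\Omega$ is $\sqrt{n!}\,\Pi(f_1\ot\cdots\ot f_n)$. So, by induction on $n$, $\cP\Omega$ is dense in $\cD$ and in $\cC$. By (W), if $X\in\cP$ and $X\Omega=0$, then $X=0$.

Set $\psi(f)=\phi'(f)e^{\pi iQ^3}$. Conjugate by $\Sigma$ and use that $C=\sigma^3\sigma^1$ is the invariant bilinear form on $V$. One finds $U(g)\psi(f)U(g)^{-1}=\psi(gf)$, while $U(g)\phi(f)U(g)^{-1}$ is $\phi(gf)$ on even vectors and $\phi(\sigma^3g\sigma^3f)$ on odd ones.

\subsection{Local operators}
For $F\in\cD'$ with only even components consider the $SU(2)$-invariant equation
\begin{equation}\label{weak}
\phi(f)F=\psi(f)F\qquad(f\in\cE).
\end{equation}
Write $F_n=(-1)^{n/2}(n!)^{-1/2}\Sigma\sF_n$ and $\ub=(\beta_1,\dots,\beta_{n-1})$. The components of (\ref{weak}) are
\begin{multline}\label{comp}
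\int_\R\Big(Cf(\beta+\pi i)\cdot_1\sF_n(\beta,\ub)-(-1)^{n/2}Cf(\beta-\pi i)\cdot_n\sF_n(\ub,\beta)\Big)d\beta\\
=(n-1)\,\Sigma\Pi\Sigma\Big(f\ot\sF_{n-2}+(-1)^{n/2}\sF_{n-2}\ot f\Big),
\end{multline}
where $\cdot_j$ is contraction with the $j$-th factor. For an exponentially bounded solution of (\ref{ax1})--(\ref{ax3}), the left side is an integral around the strip $0\le\Im\beta\le2\pi$, and the right side is the sum of the residue contributions. Thus (\ref{weak}) is the weak form of the axioms.

A solution $F$ of (\ref{weak}) defines a {\it local operator}
\[
O:\cP\Omega\longrightarrow\cD',\qquad OX\Omega=XF.
\]
It commutes with $(-1)^N$ and $\phi(f)$, and by (W) and (\ref{weak}) with $\psi(f)$. Conversely a map with these properties comes from the solution $F=O\Omega$. We say that $O$ has spin $s$ if $B_tF=e^{st}F$. We call $O$ {\it chiral} if the form $(1+P)^{-r}O(1+P)^{-r}$ is bounded for some $r$, so that $O$ extends to a map $\cC\to\cC'$. Let $\cV_s$ be the space of chiral operators of spin $s$. The {\it chiral subspace} is $\cV=\oplus_{s\in\mathbb Z}\cV_s$.

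For chiral $O$ set $O(a)=e^{iaP}Oe^{-iaP}$ and $O(u)=\int u(a)O(a)da$. We write $\hat u(p)=\int u(a)e^{iap}da$.

\begin{lemma}\label{local}
Let $O,O'$ be chiral. For $u\in\mathcal S(\R)$, $O(u)$ maps $\cC$ and $\cC'$ continuously into themselves. If $u,u'\in C_c^\infty(\R)$ have disjoint supports, then $O(u)$ and $O'(u')$ commute.
\end{lemma}

\pf The method is that of \cite{FH}. Let $E_l$ be the spectral projection of $P$ for $[l,l+1)$. Then $\|E_lO(u)E_{l'}\|$ is at most $(1+l)^r(1+l')^r$ times a rapidly decreasing function of $l-l'$. This gives the first assertion.

For the second we may assume $\mathrm{supp}\,u<0<\mathrm{supp}\,u'$, by a partition of unity and a translation. We may also assume that $O'$ commutes or anticommutes with $e^{\pi iQ^3}$. Multiplication by $e^{\pm iae^\beta}$, $a\ge0$, preserves $\cE_\pm$. Hence $O(u)$ commutes with $\phi(\cE_+)$, and $O'(u')$ commutes with $\psi(\cE_-)$. So one of $O'(u')$, $O'(u')(-1)^N$ commutes with $\phi'(\cE_-)$.

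For a finite particle vector $\Xi\in\cC$ we have $\|P^r\phi(f)^m\Xi\|\le c^{m+1}\sqrt{m!}$, with $c$ independent of $m$. So the exponential series converges in $\cC$, and the closure of $O(u)$ commutes with $e^{i\phi(f)}$. It is therefore affiliated with $\mathcal M'$. In the same way, by (W), the closure of $O'(u')$ or of $O'(u')(-1)^N$ is affiliated with $\mathcal M$. Closed operators affiliated with commuting algebras commute weakly on any common domain of theirs and their adjoints. Since $O(u)$ commutes with $(-1)^N$, the lemma follows. \qed

\subsection{Uniqueness}
For $F\in\cD'$ of spin zero put
\[
\nu_n(F)=\int_{\R^{n-1}}|F_n(\ub,0)|^2d\ub,\qquad\text{so that}\qquad
\|\gamma(P)F_n\|^2=\nu_n(F)\int_0^\infty|\gamma(p)|^2\frac{dp}p.
\]
If $O\in\cV_s$, then $\nu_n(P^{-s}O\Omega)<\infty$ for $n\ge2$. This implies that $F=O\Omega$ satisfies
\begin{equation}\label{growth}
\int_{A\times\R}(1+e^{\beta})^{-2s}|F_n(\ub,\beta)|^2d\ub\,d\beta<\infty\quad\text{for all compact }A\subset\R^{n-1}.
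\end{equation}

Let $\zeta(\beta)$ be the minimal form factor of \cite[\S4.1]{NT}. It satisfies $\zeta(\beta-2\pi i)=\zeta(-\beta)=S_0(\beta)\zeta(\beta)$. It is holomorphic on $-2\pi\le\Im\beta\le0$, where its only zeros are simple ones at $0$ and $-2\pi i$, and $|\zeta(\beta)|=e^{|\beta|/4}|\beta|^{O(1)}$ at infinity.

\begin{prop}\label{unique}
Let $(\sF_n)$ have spin $s\in\mathbb Z$ and satisfy $(\ref{ax1})$, $(\ref{comp})$ and $(\ref{growth})$.

\noindent$(1)$. If $s\le0$, then $\sF_n=0$ for $n\ge2$.

\noindent$(2)$. If $s=1$ or $2$, the sequence is determined by $\sF_2$.

\noindent$(3)$. If $s=1$, then $\sF_2=e^{(\beta_1+\beta_2)/2}\zeta(\beta_1-\beta_2)v$ with $v\in S^2V$. If $s=2$ and $\sF_2$ is $SU(2)$-invariant, it is unique up to a scalar.
\end{prop}

\pf Subtracting a multiple of $\Omega$, we may assume $\sF_0=0$. Let $\sF_n$ be the first non-zero term, so that the right side of (\ref{comp}) vanishes. Apply the Paley-Wiener theorem to $(1+e^{\beta/4})^{-4s}\sF_n(\ub,\beta)$. It shows that, for almost all $\ub$, this function lies in the Hardy space of $0<\Im\beta<2\pi$, and that (\ref{ax2}) holds for the boundary values. With (\ref{ax1}) we get
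\[
\sF_n(\ub,\beta+2\pi i)=(-1)^{n/2}S_{1n}(\beta_1-\beta)\cdots S_{n-1,n}(\beta_{n-1}-\beta)\sF_n(\ub,\beta).
\]
This continues $\sF_n$ to $-1<\Im\beta<2\pi+1$ with the same type of bound. In particular all derivatives in $\beta_n$ are locally square integrable on $\R^n$. By (\ref{ax1}) the same is true for each variable, so $\sF_n$ is smooth. Since $\sP S(0)=-1$, it vanishes when two arguments coincide.

Assume $s\le n/2$. Then $G(\beta)=e^{-n\beta/4}\sF_n(\ub,\beta)/\prod_{j<n}\zeta(\beta_j-\beta)$ is holomorphic and $O(e^{|\Re\beta|/2})$ in the closed strip, and
\begin{equation}\label{diff}
G(\beta+2\pi i)=\prod_{j<n}\frac{\beta-\beta_j+\pi i\sP_{jn}}{\beta-\beta_j+\pi i}\;G(\beta).
\end{equation}
The matrix is a contraction for $\Im\beta\ge0$, and its inverse is a contraction for $\Im\beta\le0$. Hence $G$ is entire, with the same bound everywhere. It follows that $G(\beta)=\int e^{y\beta}\gamma(y)dy$ for a distribution $\gamma$ supported in $[-\frac12,\frac12]$.

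After clearing denominators, (\ref{diff}) is a linear differential equation for $\gamma$ with leading coefficient $e^{2\pi iy}-1$. It is regular on $0<|y|<1$, so $\gamma$ is supported at $0$. Thus $G$ is a polynomial bounded on $i\R$, that is, a constant. The term of order $1/\beta$ in (\ref{diff}) gives $\sum_j(1-\sP_{jn})G=0$, so $G\in S^nV$. By (\ref{ax1}) we conclude that
\[
\sF_n=e^{\frac n4\sum\beta_j}\prod_{j<l}\zeta(\beta_j-\beta_l)\,v,\qquad v\in S^nV\text{ constant}.
\]
This has spin $n^2/4$, which forces $n=2$ and $s=1$.

Only the last assertion remains. Put $\beta=\beta_2-\beta_1$ and write
\[
\sF_2=e^{\beta_1+\beta_2}\zeta(-\beta)\frac{u(\beta)}{\beta-\pi i}\,\mathbf e_0.
\]
Then $u$ is entire, even, $2\pi i$-antiperiodic and $O(e^{|\Re\beta|})$. So it is a multiple of $\cosh(\beta/2)$. \qed

In particular $\cV_s=0$ for $s<0$, and $\cV_0=\C1$.

\section{Chiral subspace}
Let $\chi\in C_c^\infty(\R)$ be real and equal to $1$ near $0$. For $J\in\cV_1$, $O\in\cV$ and $m\in\mathbb Z$ set
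\begin{equation}\label{modes}
J_{(m)}O=J\big((a-i0)^m\chi\big)\,O-O\,J\big((a+i0)^m\chi\big).
\end{equation}
We shall see that this is well defined. These are the coefficients of the operator product expansion on the light ray.

\begin{theorem}\label{main}
$(1)$. The space $\cV_1$ has a basis of Hermitian operators $J^1,J^2,J^3$ with $J^b_{(0)}O=[Q^b,O]$ for all $O\in\cV$. They satisfy $(\ref{km})$ on $\cC$ with $k=1$. Up to a constant factor, the form factors of $J^1+iJ^2$ are the hypergeometric integrals of spin one of \cite{KS,NT,N}.

\noindent$(2)$. The operations $J^b_{(m)}$ define an action of $\widehat{sl_2}$ on $\cV$, and $\cV\simeq V(\Lambda_0)$. The spin corresponds to the homogeneous degree.

\noindent$(3)$. The polynomials in the $J^b(u)$, $u\in C_c^\infty(\R)$, applied to $\Omega$ are dense in $\cH^{ev}$. The map $O\mapsto e^{-P}O\Omega$ identifies $\cH^{ev}$ with the completion of the unitary module $V(\Lambda_0)$.

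\noindent$(4)$. There is a unique $SU(2)$-invariant $\Theta\in\cV_2$ with $[\Theta(\chi),O]=[P,O]$ for all $O\in\cV$. It is the Sugawara tensor, and
\[
k=8\pi^2\sum_n\nu_n(P^{-1}J^3\Omega)=1,\qquad c=48\pi^2\sum_n\nu_n(P^{-2}\Theta\Omega)=1.
\]
\end{theorem}

The proof uses the following theorem, which is proved in section 4. The sequences $F^Q$ and $F^K$ in it are the form factors of the charge and of the boost generator of a half line. We put $d(f)=\phi'(f)-\phi(f)$.

\begin{theorem}\label{exist}
There are $F^Q,F^K\in\cD'$ of spin zero, annihilated by $Q^3$ and with components only for even $n\ge2$, which have the following properties.

\noindent$(1)$. For $f\in\cE$ we have $d(f)F^Q=\frac12\sigma^3f$ and $d(f)F^K=-i\,df/d\beta$, where the right sides are in $\cH_1$.

\noindent$(2)$. All $\nu_n(F^K)$ are finite, and $8\pi^2\sum_nn\,\nu_n(F^Q)\le2\sqrt2$.

\noindent$(3)$. The local operator $J$ with $J\Omega=-iPF^Q$ is Hermitian and chiral, and
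\begin{equation}\label{L2}
\int_\R|\la\Xi,J(a)\Xi'\ra|^2da\le\mathrm{const}\,\|(1+P)^{1/2}\Xi\|^2\|(1+P)^{1/2}\Xi'\|^2\qquad(\Xi,\Xi'\in\cC).
\end{equation}
\end{theorem}

Since $[P,d(f)]=d(e^\beta f)$, property (1) implies
\begin{equation}\label{descend}
d(f)PF^Q=0,\qquad d(f)(-iPF^K)=Pf,\qquad d(f)P^2F^K=0.
\end{equation}
In particular $PF^Q$ and $P^2F^K$ solve (\ref{weak}).

Put $J^3=J$. It is non-zero by (1). By Proposition \ref{unique}, $\cV_1$ is the adjoint representation of $SU(2)$, and we define $J^1,J^2$ by rotating $J^3$. From (\ref{L2}) we have
\begin{equation}\label{block}
\|E_lJ^b(u)E_{l'}\|\le\mathrm{const}\,(1+l)^{1/2}(1+l')^{1/2}\|\hat u\|_{L^2[l-l'-1,\,l-l'+1]}.
\end{equation}
Hence $J^b(u):\cC\to\cC$ extends continuously to the Sobolev space $W^{\infty,2}$ of functions with all derivatives in $L^2$.

If $u=(a+i0)^m\chi$, then $\hat u$ is polynomially bounded and decreases rapidly at $+\infty$. By (\ref{block}), $J^b(u)$ acts on $\cC$, and $J^b(\bar u)$ acts on $\cC'$. So (\ref{modes}) is a form bounded by a power of $P$. By Lemma \ref{local} it does not depend on $\chi$, and for $m<0$ one may take $\chi=1$. Shrinking the support of $\chi$, we see that it commutes with $\phi(e^{i\ep e^\beta}f)$ and $\psi(e^{-i\ep e^\beta}f)$ for all $\ep>0$, hence for $\ep=0$. Thus $J^b_{(m)}$ maps $\cV_s$ to $\cV_{s-m}$. The distribution $u\mapsto[J^b(u),O]$ is supported at $0$, so
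\begin{equation}\label{ope}
[J^b(u),O]=\sum_{m\ge0}\frac{u^{(m)}(0)}{m!}J^b_{(m)}O.
\end{equation}

The next lemma identifies the charges. Let $\bar F^K$ be the average of $F^K$ over $SU(2)$. The equation for $F^K$ in Theorem \ref{exist} (1) is $SU(2)$-invariant when written with $\psi$ in place of $\phi'$. So $\bar F^K$ satisfies it too, and also (\ref{descend}).

\begin{lemma}\label{ward}
We have $J^b_{(0)}O'=[Q^b,O']$ on $\cP\Omega$ for all $O'\in\cV$. If the operator $\Theta$ with $\Theta\Omega=-P^2\bar F^K$ is chiral, then $[\Theta(\chi),O']=[P,O']$.
\end{lemma}

\pf Let $(O,F,A)$ be $(J^3,F^Q,Q^3)$ or $(\Theta,-iP\bar F^K,P)$. In both cases $O\Omega=-iPF$ and $d(f)F=Af$. Put $\chi_R(a)=\chi(a/R)$. By Lemma \ref{local}, $[O(\chi_R),O'(u)]$ does not depend on $R$ for large $R$. So it suffices to show that $O(\chi_R)X\Omega\to AX\Omega$ weakly in $\cH$ for $X=\phi(f_1)\cdots\phi(f_l)\in\cP$.

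Set $X'=\phi'(f_l)\cdots\phi'(f_1)$. By (W), $X'\Omega=X\Omega$ and
\[
X'-X=\sum_j\phi(f_1)\cdots\phi(f_{j-1})\,\phi'(f_l)\cdots\phi'(f_{j+1})\,d(f_j).
\]
Hence $(X'-X)F=AX\Omega$. Now $O(a)$ commutes with $X$ for $a\le0$ and with $X'$ for $a\ge0$. Integrating by parts over $a\ge0$ we get
\[
O(\chi_R)X\Omega=AX\Omega+XO(\chi_R)\Omega-(X'-X)\gamma(RP)F,\qquad\gamma(p)=-\int_0^\infty\chi'(a)e^{iap}da.
\]
The vector $O(\chi_R)\Omega=-iRP\hat\chi(RP)F$ is bounded in $\cC$ and tends weakly to zero. It remains to show that $d(f)\gamma(RP)F\to0$ in $\cC$ for all $f\in\cE$ and $\gamma\in\mathcal S$. Commuting powers of $P$ through $d(f)$, we see that convergence in $\cH$ is enough.

In the second case $\gamma(RP)F$ itself tends to zero in $\cC$. In the first case it is not normalizable, and we need a cancellation. By (\ref{ann}) the annihilation parts are $O(R^{-1/2})$. The creation part applied to $\Xi=\gamma(RP)F_n$ is
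\[
\sqrt{n+1}\,\Pi\big((L-1)f\ot\Xi\big),
\]
where $L$ is an ordered product of the unitary matrices $(\sP\check S)_{j0}(\beta_j-\beta_0)$, $1\le j\le n$. If these are replaced by their limits $i\sigma^3_j\sigma^3_0$, then $L$ acts as $1$, because $n$ is even and $Q^3\Xi=0$. Put $e^t=\sum_{j\ge1}e^{\beta_j}$. For $t<\beta_0$, (\ref{Sinf}) gives
\[
|(L-1)f\ot\Xi|\le\mathrm{const}\,\min\Big(1,\frac n{\beta_0-t}\Big)|f|\,|\Xi|.
\]
By (\ref{cre}) the squared norm of the creation part is at most a constant times
\[
\sum_n\nu_n(F)\int d\beta\,|f(\beta)|^2\Big[\int_{-\infty}^\beta\min\Big(1,\frac{n^2}{(\beta-t)^2}\Big)|\gamma(Re^t)|^2dt+\int_\beta^\infty e^{t-\beta}|\gamma(Re^t)|^2dt\Big].
\]
The second inner integral is $O(e^{-\beta}/R)$. The first is $O(n)$ and tends to zero. Since $\sum n\nu_n(F)<\infty$, dominated convergence applies. The cases $b=1,2$ follow by rotation. \qed

\noindent{\it Proof of Theorem \ref{main}.}

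{\it Step 1. The current algebra.} The operator $J^b_{(m)}J^c\in\cV_{1-m}$ is zero for $m\ge2$ and a scalar for $m=1$. For $m=0$ it is $i\ep^{bcd}J^d$ by Lemma \ref{ward}. So (\ref{ope}) gives (\ref{km}) up to the value of the central term. That term is read off from
\[
\la J^b(u)\Omega,J^c(w)\Omega\ra=\delta^{bc}\sum_n\nu_n(F^Q)\int_0^\infty\overline{\hat u(p)}\hat w(p)\,p\,dp.
\]
We find $k=8\pi^2\sum_n\nu_n(F^Q)$. Only $n\ge2$ occurs, so Theorem \ref{exist} (2) gives
\[
0<k\le\sqrt2.
\]
Apply (\ref{km}) to the left and right factors in (\ref{modes}), and use $(a-i0)^{-1}-(a+i0)^{-1}=2\pi i\delta(a)$. This gives
\begin{equation}\label{aff}
[J^b_{(m)},J^c_{(l)}]=i\ep^{bcd}J^d_{(m+l)}+\tfrac k2\,m\,\delta^{bc}\delta_{m+l,0}.
\end{equation}

{\it Step 2. The level.} Let $\iota(O)=e^{-P}O\Omega$. This map from $\cV$ to $\cC$ is injective. Put
\[
u_m(a)=\Big(\frac{1+ia}{1-ia}\Big)^m,\qquad J^b_m=J^b\big(u_m-(-1)^m\big)+(-1)^mQ^b.
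\]
Expand $u_m=\sum_{l\ge m}c_{ml}(a-i)^l$, where $c_{mm}\ne0$. We claim that
\begin{equation}\label{state}
J^b_m\,\iota(O)=\sum_{l\ge m}c_{ml}\,\iota(J^b_{(l)}O).
\end{equation}
By partial fractions there are three cases.

For a constant, $Q^b\iota(O)=\iota(J^b_{(0)}O)$ by Lemma \ref{ward}. For $u=(a-i)^l$ with $l<0$, we have $J^b(u)e^{-P}=e^{-P}J^b((a-i0)^l)$ and $J^b((a+i0)^l)\Omega=0$. Hence $J^b(u)\iota(O)=\iota(J^b_{(l)}O)$. For $u=(a+i)^l$ with $l<0$, we have $J^b(u)\Omega=0$, and (\ref{ope}) gives
\[
J^b(u)e^{iaP}O\Omega=\sum_{j\ge0}\frac{u^{(j)}(a)}{j!}e^{iaP}(J^b_{(j)}O)\Omega\qquad(a\in\R).
\]
Both sides continue analytically to $a=i$. This proves (\ref{state}).

So the $J^b_m$ act on $\iota(\cV)$. By (\ref{km}) they satisfy (\ref{aff}). Moreover $J^b_{-m}$ is adjoint to $J^b_m$, and $J^b_m\Omega=0$ for $m\ge0$. The submodule $\mathcal L$ generated by $\Omega$ is therefore a unitary module of highest weight $k\Lambda_0$. Such a module is irreducible and has an integer level \cite{Kac}. Hence $k=1$ and $\mathcal L\simeq V(\Lambda_0)$.

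{\it Step 3. The stress tensor.} The element $\Theta_0=\sum_bJ^b_{(-1)}J^b_{(-1)}1\in\cV_2$ is $SU(2)$-invariant. It is non-zero, since $J^c_{(1)}\Theta_0=3J^c_{(-1)}1=6\pi iJ^c$. Also $\bar F^K_2\ne0$ by Theorem \ref{exist} (1). By Proposition \ref{unique}, $\Theta_0\Omega$ is a non-zero multiple of $P^2\bar F^K$, and $\Theta_0$ spans the invariants of $\cV_2$. So the operator $\Theta$ of Lemma \ref{ward} is chiral, and $[\Theta(\chi),O]=[P,O]$ for all $O\in\cV$.

Taking $O=J^b$ fixes the multiple. The usual Sugawara computation from (\ref{km}) gives $\Theta=\frac{2\pi}3\sum_b:\!J^bJ^b\!:$, with two-point function $c/(8\pi^2a^4)$ and $c=3k/(k+2)=1$. The spectral representation of the same function is $6a^{-4}\sum_n\nu_n(\bar F^K)$. This proves (4).

{\it Step 4. The chiral subspace.} By (\ref{state}), $J^b_m$ maps $\iota(\cV_{\le s})$ into $\iota(\cV_{\le s-m})$. So $\iota(\cV_{\le s})$ is orthogonal to the homogeneous components of $\mathcal L$ of degree greater than $s$. It follows that $\iota(\cV)=\mathcal L\oplus\mathcal W$, with a submodule $\mathcal W$ orthogonal to $\mathcal L$.

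Suppose $\mathcal W\ne0$. Then the subspace $\mathcal W_0\subset\mathcal W$ killed by all $J^b_m$, $m>0$, is non-zero and stable under the $Q^b$. For $\xi\in\mathcal W_0$ we have
\[
0\le\|(J^1_{-1}\pm iJ^2_{-1})\xi\|^2=\la\xi,(1\mp2Q^3)\xi\ra.
\]
So $Q^3$ has norm at most $\frac12$ on $\mathcal W_0$. Its spectrum on $\cH^{ev}$ consists of integers. Hence $Q^3$, and with it every $Q^b$, vanishes on $\mathcal W_0$.

Write $\xi=\iota(O)$. By (\ref{state}), $J^b_{(m)}O=0$ for all $m\ge0$. By (\ref{ope}), $O(u)$ then commutes with the currents, hence with $\Theta_0$ and its translates. Step 3 gives $[P,O]=0$. So $\xi\in\C\Omega\subset\mathcal L$, a contradiction.

Therefore $\iota(\cV)=\mathcal L$. By (\ref{state}), $\iota$ maps submodules of $\cV$ to submodules of $\mathcal L$, so $\cV$ is irreducible. Its vector $1$ has highest weight $\Lambda_0$. This proves (2).

{\it Step 5. Completeness.} Let $\mathcal B$ be the algebra generated by the $J^b(u)$, $u\in C_c^\infty$. Let $\cH_J$ be the closure of $\mathcal B\Omega$, and $\cC_J=\cC\cap\cH_J$. Since $\mathcal B\Omega$ is invariant under $e^{iaP}$, it is dense in $\cC_J$ in the topology of $\cC$. The same holds for $\iota(\cV)=\mathcal L$, because both $C_c^\infty$ and the span of the $u_m-(-1)^m$ are dense in $W^{\infty,2}$.

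For odd $j\ge1$ let $I_j=\sum_le^{j\beta_l}$. We have $0\le I_j\le P^j$ and $[I_j,\phi(f)]=\phi(e^{j\beta}f)$, and similarly for $\psi$. So $[I_j,\cdot]$ preserves $\cV$. The bounded operator $I_jP^{-j}$ maps $P^j\iota(O)$ to $\iota([I_j,O])$, and therefore preserves $\cH_J\ominus\C\Omega$.

The odd power sums determine a finite multiset of positive numbers. Hence $\cH_J$ is invariant under multiplication by bounded symmetric functions, chosen independently for each $n$. The two-particle form factors of $J^1,J^2,J^3,\Theta$ span $V\ot V$ almost everywhere. Consequently $\cH_2\subset\cH_J$.

Let $\mathcal B_-\subset\mathcal B$ be generated by test functions supported in $a<0$. Suppose that $\eta\in\cC'$ annihilates $\mathcal B_-\Omega$, and let $B\in\mathcal B$. Then $\la\eta,e^{iaP}B\Omega\ra$ is holomorphic for $\Im a>0$ and vanishes for large negative $a$, hence identically. So $\mathcal B_-\Omega$ is dense in $\cC_J$.

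Let $Y=\phi(f_1)\phi(f_2)$. Then $Y\Omega\in\cC_J$, and $YB\Omega=BY\Omega\in\cC_J$ for $B\in\mathcal B_-$. Thus $Y$ preserves $\cC_J$. Products of such $Y$ create a dense subspace of $\cH^{ev}$. This proves (3).

{\it Step 6. The integral formula.} Consider the solution of spin one in \cite{N}, which is the case $m=1$, $r=0$ there. Its $n$-particle term is $e^{\frac n4\sum\beta_j}\prod_{j<l}\zeta(\beta_j-\beta_l)$ times an integral over $n/2-1$ variables $\alpha$. Apart from factors of polynomial growth, the integrand is a product of terms
\[
\frac{e^{-l\alpha}}{\prod_{j=1}^n(1-e^{\beta_j-\alpha})},\qquad l=3,5,\dots,n-1.
\]
As $\beta_n\to\pm\infty$ with the other $\beta_j$ bounded, each integration gives a factor $(1+e^{\beta_n})^{-1}|\beta_n|^{O(1)}$. So $|\sF_n|\le e^{\beta_n/2+|\beta_n|/4}|\beta_n|^{O(1)}$, and likewise in the strip. Hence (\ref{comp}) and (\ref{growth}) hold with $s=1$. The solution has weight one under $Q^3$, so by Proposition \ref{unique} it is a multiple of that of $J^1+iJ^2$. \qed

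\section{Some properties of the XXZ chain}
In this section we prove Theorem \ref{exist}. Let $0<\lambda\le1$, $x=-q=e^{-\lambda}$ and $\ell=\pi^2/2\lambda$. Constants denoted by $c_0$ do not depend on $\lambda$.

Let $\cK=\cK_0\oplus\cK_1$ be the sum of the two level one modules of $U_q(\widehat{sl_2})$, with the inner product of Appendix A. Let $D\ge0$ be the principal degree, $\sK=\lambda D/\pi$, and $\sQ$ half the $sl_2$-weight. There are vertex operators $\Phi_\pm$ and $Z_\pm(\beta)$ which exchange $\cK_0$ and $\cK_1$ and have the following properties (see Appendix A).

\medskip\noindent
{\bf (V1)} The $\Phi_\ep$ are bounded operators on the completion $\bar\cK$, and
\[
\sum_\ep\Phi_\ep^\dagger\Phi_\ep=1,\quad\Phi_\ep\Phi_{\ep'}^\dagger=\delta_{\ep\ep'},\quad\Phi_\ep x^D=x^D\Phi_{-\ep}^\dagger,\quad[\sQ,\Phi_\ep]=-\tfrac\ep2\Phi_\ep.
\]

\noindent
{\bf (V2)} As Fourier series, $Z_\mu(\beta)^\dagger=Z_{-\mu}(\bar\beta+\pi i)$, $[\sQ,Z_\mu]=\frac\mu2Z_\mu$ and $e^{it\sK}Z_\mu(\beta)e^{-it\sK}=Z_\mu(\beta-t)$. On $\cK_\kappa$ we have $Z_\mu(\beta+2\ell)=(-1)^\kappa\mu Z_\mu(\beta)$.

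\medskip\noindent
{\bf (V3)} For real $\beta$, $Z_\mu(\beta)\Phi_\ep=\tau_\lambda(\beta)\Phi_\ep Z_\mu(\beta)$ as convergent matrix elements. The function $\tau_\lambda=e^{ip_\lambda}$ is holomorphic on $0\le\Im\beta\le\pi$, and
\[
p_\lambda(0)=\frac\pi2,\qquad p_\lambda'(\beta)=\sum_{m\in\mathbb Z}\frac1{\cosh(\beta+2m\ell)},\qquad\tau_\lambda(\beta+\pi i)\tau_\lambda(\beta)=1.
\]

\noindent
{\bf (V4)} For $v,v'\in\cK$ the $V^{\ot n}$-valued matrix element $M_n=\la v',Z(\beta_1)\cdots Z(\beta_n)v\ra$ converges if $\Im(\beta_j-\beta_{j+1})>\pi$, and continues meromorphically. In the region $\Im(\beta_j-\beta_l)>-\pi$ $(j<l)$ its only poles are simple ones at $\beta_j-\beta_l\in\pi i+2\ell\mathbb Z$. For adjacent factors
\[
Z(\beta_1)Z(\beta_2)=\check S_\lambda(\beta_1-\beta_2)Z(\beta_2)Z(\beta_1),\qquad
\mathrm{res}_{\beta_1=\beta_2+\pi i}\,Z_{-\mu}(\beta_1)Z_{\mu'}(\beta_2)=\frac{i\delta_{\mu\mu'}}{2\pi}.
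\]
On $\R$ the matrix $\check S_\lambda$ is symmetric and unitary, and $\check S_\lambda\to\check S$ as $\lambda\to0$.

\subsection{The trace as a Fock state}
For $f\in\cE_+$ put $Z(f)=\sum_\mu\int_\R f^\mu(\beta)Z_\mu(\beta)d\beta$. This is a series in the Fourier modes $Z_m$, where $Z_m$ raises $D$ by $m$ and we suppress the index $\mu$. Its coefficients, multiplied by $1+x^m$, decrease rapidly in $m$. On $\cK_\kappa$,
\[
Z(f)=\int_{-\ell}^\ell f^{[\kappa]}\cdot Z\,d\beta,\qquad f^{[\kappa]}(\beta)=\sum_m\big((-1)^\kappa\sigma^3\big)^mf(\beta+2m\ell).
\]
We call a polynomial in the $Z(f)$ {\it finite} if it involves only finitely many modes.

For $\kappa=0,1$ let $\cH^{\lambda,\kappa}$ be the Fock space of section 2.1, with $\check S_\lambda$ and $[-\ell,\ell]$ in place of $\check S$ and $\R$. Let $\Omega^\kappa$ be its vacuum. We let $Z(f)$ act on its $n$-particle vectors as $z^\dagger(f^{[\kappa+n]})+z((f^{[\kappa+n]})^*)$.

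\begin{lemma}\label{wick}
For a finite polynomial $X$, $v\in\cK_\kappa$ and $v'\in\cK$,
\[
\la v',Xv\ra=\sum_n\frac1{\sqrt{n!}}\int_{[-\ell,\ell]^n}M_n\cdot(X\Omega^\kappa)_n.
\]
\end{lemma}

\pf We use induction on the degree of $X$. Apply the formula with $v'$ replaced by $Z(f)^\dagger v'$. Then $M_n$ is replaced by the integral of $f^{[\kappa+n]}(\beta_0)\cdot M_{n+1}(\beta_0,\dots,\beta_n)$ over a period, with $\Im\beta_0>\pi$. Move this contour to the real line. The integral over the real line gives the term with $z^\dagger$, since by the exchange relation the pairing with $M_{n+1}$ is invariant under the symmetric group. For the same reason the $n$ poles $\beta_0=\beta_j+\pi i$ contribute equally. By (V4) their sum is the term with $z$. \qed

Let $\cK^\infty$ be the space of $v\in\bar\cK$ such that, for each $n$,
\[
\|Z_{m_1}\cdots Z_{m_n}v\|\le c_n(v)\prod_j(1+x^{m_j})\qquad\text{for all }m_1,\dots,m_n.
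\]
Here the modes act on the homogeneous components of $v$. Lemma \ref{wick}, applied to $X^\dagger X$, shows that $\cK\subset\cK^\infty$. Every $Z(f)$ acts on $\cK^\infty$ by an absolutely convergent series, and Lemma \ref{wick} extends to all polynomials $X$.

Let $\rho(X)$ be obtained from $X$ by multiplying every test function by $\tau_\lambda$. By (V3),
\[
\la Z_m^\dagger v',\Phi_\ep v\ra=\la v',\Phi_\ep\rho(Z_m)v\ra\qquad(v,v'\in\cK).
\]
This extends to $v\in\cK^\infty$ by truncation in $D$ and dominated convergence. Write $\rho(Z_m)=\sum_lt_lZ_{m-l}$. Since $\tau_\lambda$ is holomorphic on the closed strip, $\sum_l|t_l|(1+x^{m-l})=O(1+x^m)$. Hence $\Phi_\ep$ preserves $\cK^\infty$, and on this space
\begin{equation}\label{inter}
X\Phi_\ep=\Phi_\ep\,\rho(X).
\end{equation}
Accordingly we put $\rho(A)=\sum_\ep\Phi_\ep^\dagger A\Phi_\ep$ for bounded $A$. By (V1) this is a unital endomorphism which preserves $A\mapsto\mathrm{tr}(x^{2D}A)$.

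\begin{prop}\label{trace}
Let $\omega_\kappa(A)=\mathrm{tr}_{\cK_\kappa}(x^{2D}A)/\mathrm{tr}_{\cK_\kappa}x^{2D}$. Then $\omega_\kappa(X^\dagger X)=\|X\Omega^\kappa\|^2$ for every polynomial $X$.
\end{prop}

\pf By continuity it suffices to treat finite $X$. Let $v$ run over a homogeneous orthonormal basis of $\cK_\kappa$, and let $\pi_v$ be its weight in $\omega_\kappa$. Put $\omega_v^j(A)=\la v,\rho^{2j}(A)v\ra$. Then $\sum_v\pi_v\omega^j_v=\omega_\kappa$ on bounded operators, for every $j$.

Let $Y$ be a finite polynomial. The $n$-particle component of $\rho^{2j}(Y)\Omega^\kappa$ is that of $Y\Omega^\kappa$ multiplied by $\prod_l\tau_\lambda(\beta_l)^{2j}$. Since $p'_\lambda>0$, Lemma \ref{wick} and the Riemann-Lebesgue lemma give
\[
\lim_{j\to\infty}\omega_v^j(Y)=\la\Omega^\kappa,Y\Omega^\kappa\ra.
\]
Let $e_L$ be the projection onto $D\le L$. By (\ref{inter}) and the Schwarz inequality,
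\[
|\omega_v^j(Y)-\omega^j_v(e_LY)|^2\le\omega^j_v(1-e_L)\,\omega^j_v(Y^\dagger Y).
\]
The operator $e_LY$ is bounded. So in $\sum_v\pi_v\omega_v^j(e_LY)$ the vectors outside a large finite set contribute little, uniformly in $j$. Letting $j\to\infty$ we obtain
\[
|\omega_\kappa(e_LY)-\la\Omega^\kappa,Y\Omega^\kappa\ra|\le\omega_\kappa(1-e_L)^{1/2}\|Y\Omega^\kappa\|.
\]
Take $Y=X^\dagger X$ and let $L\to\infty$. \qed

Let $\mathcal F$ be the space of Hilbert-Schmidt operators on $\bar\cK$, on which operators act by left multiplication. Let $\Omega_\lambda=x^D/\|x^D\|\in\mathcal F$. The two modules have the same principal character. So Proposition \ref{trace} gives an isometric embedding
\begin{equation}\label{embed}
\cH^{\lambda,0}\oplus\cH^{\lambda,1}\subset\mathcal F,\qquad X\Omega_\lambda=2^{-1/2}(X\Omega^0\oplus X\Omega^1).
\end{equation}

\subsection{The chain}
Set $\sigma_1^b=\sum_{\ep,\ep'}(\sigma^b)_{\ep\ep'}\Phi_\ep^\dagger\Phi_{\ep'}$ and $\sigma^b_j=\rho^{j-1}(\sigma^b_1)$. By (V1) these are the Pauli matrices of a half-infinite chain, and the image of $\rho^j$ commutes with the first $j$ sites. Define $T\Xi=\sum_\ep\Phi_\ep^\dagger\,\Xi\,\Phi_{-\ep}^\dagger$ on $\mathcal F$. By (V1) and (\ref{inter}),
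\[
T\Omega_\lambda=\Omega_\lambda,\qquad TA=\rho(A)T,\qquad TX\Omega_\lambda=\rho(X)\Omega_\lambda.
\]
In particular $T$ is an isometry. Let $\hat K$ be the generator of $\Xi\mapsto e^{it\sK}\Xi e^{-it\sK}$, and set
\[
H=T^\dagger\hat KT-\hat K\qquad\text{on }D(\hat K)\cap D(\hat KT).
\]
On polynomials $\hat K$ acts as the derivation $f\mapsto-i\,df/d\beta$. Let $\delta$ be the derivation $f\mapsto p_\lambda'f$, which is defined on the image of $\rho$. For $Y$ in that image we get
\[
HY\Omega_\lambda=\delta(Y)\Omega_\lambda,\qquad\delta(Y)^\dagger=-\delta(Y^\dagger).
\]

\begin{lemma}\label{chain}
$(1)$. We have $H\ge0$.

\noindent$(2)$. For a suitable real constant $e_\lambda$ put
\[
h_j=-\frac{\lambda}{2\pi\sinh\lambda}\big(\sigma^1_j\sigma^1_{j+1}+\sigma^2_j\sigma^2_{j+1}-\cosh\lambda\,\sigma^3_j\sigma^3_{j+1}\big)+e_\lambda.
\]
Then $(1-T)\sQ\Omega_\lambda=\frac12\sigma_1^3\Omega_\lambda$ and $(1-T)^2\sK\Omega_\lambda=h_1\Omega_\lambda$.

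\noindent$(3)$. A polynomial $W$ in the $\sigma^b_j$, $j\ge2$, preserves the domain of $H$, and $[H,W]=\sum_j[h_j,W]$.
\end{lemma}

\pf (1) Let $\Delta=e^{-2\pi\hat K}$. For bounded $A$ we have $\|\Delta^{1/2}A\Omega_\lambda\|=\|A^\dagger\Omega_\lambda\|$, and the vectors $A\Omega_\lambda$ form a core for $\Delta^{1/2}$. So $T$ preserves $\|\Delta^{1/2}\cdot\|$. For $t>0$,
\[
\la\Xi,(\Delta+t)^{-1}\Xi\ra=\sup_\eta\big(2\Re\la\eta,\Xi\ra-\|\Delta^{1/2}\eta\|^2-t\|\eta\|^2\big).
\]
Replacing $\Xi,\eta$ by $T\Xi,T\eta$ gives $T^\dagger(\Delta+t)^{-1}T\ge(\Delta+t)^{-1}$. Now use $2\pi\hat K=\int_0^\infty\big((\Delta+t)^{-1}-(1+t)^{-1}\big)dt$.

(2) The first formula follows from (V1). Put $U_t=e^{it\sK}\rho(e^{-it\sK})$. With $\Phi_\ep^t=e^{it\sK}\Phi_\ep e^{-it\sK}$ we have
\[
\rho(U_t)^\dagger U_t=\sum_{\ep_1,\ep_2,\ep_3}\Phi_{\ep_1}^\dagger\Phi_{\ep_2}^\dagger\,\Phi^t_{\ep_2}\Phi_{\ep_1}\,(\Phi^t_{\ep_3})^\dagger\Phi_{\ep_3}.
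\]
Exchange $\Phi^t_{\ep_2}\Phi_{\ep_1}$ by (\ref{exI}) and use (V1). The result is the matrix $\sP R(e^{-i\lambda t/\pi})$ acting on the sites $1,2$. We call it $R_1(t)$, and put $R_j(t)=\rho^{j-1}(R_1(t))$. By (\ref{Rmat}), $R_j(t)=1+ith_j+O(t^2)$, and this defines $e_\lambda$. Thus
\[
\rho^2(e^{it\sK})\,\rho(e^{-it\sK})\,e^{it\sK}\rho(e^{-it\sK})=R_1(t).
\]
Apply this to $\Omega_\lambda$ and differentiate at $t=0$.

(3) Let $W$ act on the first $l$ sites. We have
\[
e^{it\sK}=U_t\,\rho(U_t)\cdots\rho^{l-1}(U_t)\,\rho^l(e^{it\sK}),\qquad\rho^{j-1}(U_t)=\rho^l(U_t)R_l(t)\cdots R_j(t).
\]
The factors in the image of $\rho^l$ commute with $W$ and tend strongly to $1$. Hence $e^{it\sK}We^{-it\sK}$ is strongly differentiable at $0$, and $[\hat K,W]=\sum_jj[h_j,W]$. If $W$ does not involve the first site, the same formula gives $[\hat K,\rho(W)]=\rho\big(\sum_j(j+1)[h_j,W]\big)$. The assertion follows by subtraction. \qed

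\begin{prop}\label{ineq}
Let $X$ be a polynomial, and let $(w_m)_{m\ge0}$ be a finitely supported real sequence with $w_0=0$. Put $\Xi=X\Omega_\lambda$, $\theta_m=w_m-w_{m-1}$ and $E=\la T\Xi,HT\Xi\ra$. Then
\begin{align}
\Big|\sum_{m\ge1}\theta_m\la\sQ\Omega_\lambda,HT^mX^\dagger X\Omega_\lambda\ra\Big|&\le E+c_0\sum_m\theta_m^2\,\|\Xi\|^2,\label{in1}\\
\big|\la\sQ\Omega_\lambda,H(T^2-T)\Xi\ra\big|^2&\le\frac E{\sqrt2\,\pi}.\label{in2}
\end{align}
\end{prop}

\pf Take $l$ large, and put $B=\frac12\sum_mw_m\sigma^3_{l-m}$ and $W=e^{\pm iB}$. Since $h_j$ commutes with $\sigma^3_j+\sigma^3_{j+1}$, Lemma \ref{chain} (3) gives
\[
\big\|W^\dagger[H,W]\mp i[H,B]\big\|\le c_0\sum\theta_m^2.
\]
So the positivity of $H$ on $WT^l\Xi$ shows that $|\la T^l\Xi,[H,B]T^l\Xi\ra|$ is at most the right side of (\ref{in1}). For polynomials $Y,Y'$, (\ref{inter}) and Lemma \ref{chain} (2) give
\[
\la TY\Omega_\lambda,\tfrac12\sigma^3_1TY'\Omega_\lambda\ra=\la\tfrac12\sigma^3_1\Omega_\lambda,TY^\dagger Y'\Omega_\lambda\ra=\la\sQ\Omega_\lambda,(T-1)Y^\dagger Y'\Omega_\lambda\ra.
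\]
Take $Y,Y'$ to be $\rho^m(X)$ and $\delta\rho^m(X)$, in both orders. We get
\[
\la T^l\Xi,[H,\tfrac12\sigma^3_{l-m}]T^l\Xi\ra=\la\sQ\Omega_\lambda,H(T^m-T^{m+1})X^\dagger X\Omega_\lambda\ra\qquad(m\ge1).
\]
Summation by parts gives (\ref{in1}).

Next let $\eta=\frac12\sigma^3_2\Omega_\lambda=T(1-T)\sQ\Omega_\lambda$. By Lemma \ref{chain} (3),
\[
\la\eta,H\eta\ra=\frac\lambda{4\pi\sinh\lambda}\Big\la\Omega_\lambda,\sum_{j=1}^2(\sigma^1_j\sigma^1_{j+1}+\sigma^2_j\sigma^2_{j+1})\Omega_\lambda\Big\ra.
\]
The eigenvalues of this three-site operator are $0$ and $\pm2\sqrt2$. So $\la\eta,H\eta\ra\le1/(\sqrt2\,\pi)$. The left side of (\ref{in2}) is $|\la\eta,HT^3\Xi\ra|^2$, and the Schwarz inequality for $H$ finishes the proof. \qed

\subsection{The limit}
\noindent{\it Proof of Theorem \ref{exist}.}

{\it Step 1. Compactness.} Let $A=\sQ$ or $\sK$, and let $\eta$ be the component of $A\Omega_\lambda$ orthogonal to $\Omega_\lambda$. By Lemma \ref{chain} (2), $\|(1-T)^2\eta\|\le c_0$. The constant $e_\lambda$ does not affect this bound, because $(1-T)^2\eta$ is orthogonal to $\Omega_\lambda$. Since $\hat K\eta=0$, we also have $\|(1-T_\alpha^2)^2\eta\|\le4c_0$ for all $T_\alpha=e^{-i\alpha\hat K}Te^{i\alpha\hat K}$.

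Let $F^{\lambda,\kappa}$ be the projection of $\eta$ to $\cH^{\lambda,\kappa}$ in (\ref{embed}). On this subspace the isometry $T_\alpha^2$ is the unitary multiplication by $e^{i\vartheta}$, where $\vartheta=2\sum_jp_\lambda(\beta_j-\alpha)$. So the subspace is reducing, and
\[
\int|1-e^{i\vartheta}|^4\,|F_n^{\lambda,\kappa}|^2\le16c_0^2\qquad\text{for all }\alpha.
\]
On the interval $|\alpha-\beta_1|\le1$ the phase $\vartheta$ is monotone in $\alpha$ and varies by at least $2$. Its derivative is $O(n)$, uniformly in $\lambda$. Integrating against $e^{-|\alpha|}d\alpha$ we obtain
\begin{equation}\label{tight}
\int e^{-|\beta_1|}|F^{\lambda,\kappa}_n|^2=O(n)\qquad(n\ge1),
\end{equation}
uniformly in $\lambda$. The two vacuum components are opposite. They are bounded, because $T$ exchanges $\Omega^0$ and $\Omega^1$.

Choose a sequence $\lambda\to0$ along which all $F_n^{\lambda,\kappa}$ converge weakly in these weighted spaces. Let $F$ be the limit of $2^{-1/2}(F^{\lambda,0}+F^{\lambda,1})$. This is $F^Q$ or $F^K$, according to $A$.

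The symmetrizers converge strongly as $\lambda\to0$. So $X\Omega^\kappa\to X\Omega$ in every exponentially weighted norm, where on the right $Z(f)$ is replaced by $\phi(f)$. The same holds with $\rho^m(X)$ and $\delta\rho^{m+1}(X)$ in place of $X$. The limits are then $T^mX\Omega$ and $HT^{m+1}X\Omega$, where on $\cH$
\begin{equation}\label{TH}
T=\prod_j\frac{1+ie^{\beta_j}}{1-ie^{\beta_j}},\qquad H=\sum_j\frac1{\cosh\beta_j}.
\end{equation}
In particular $\la\eta,X\Omega_\lambda\ra\to\la F,X\Omega\ra$. It follows that $F$ is even, of spin zero and annihilated by $Q^3$, that $F_0=0$, and that
\begin{equation}\label{real}
\la F,X^\dagger\Omega\ra=\overline{\la F,X\Omega\ra}.
\end{equation}
By (\ref{tight}), $\nu_n(F)<\infty$. The inequalities (\ref{in1}) and (\ref{in2}) hold in $\cH$, with $F^Q$ in place of $\sQ\Omega_\lambda$.

{\it Step 2. Property $(1)$.} Let $\omega$ be the state defined by $\Omega_\lambda$. By (V2), $Z(f^\flat)x^{2D}=x^{2D}Z(f^*)$ for $f\in\cE$. Apply the cyclicity of the trace to each monomial in the modes. The resulting series converge absolutely by Proposition \ref{trace}, and give
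\[
\omega(AXZ(f^\flat))=\omega(AZ(f^*)X)-\omega([A,Z(f^*)]X).
\]
This remains true when a constant is subtracted from $A$. Write $[A,Z(f)]=Z(\hat Af)$, so that $\hat Af$ is $\frac12\sigma^3f$ or $-i\,df/d\beta$. Since $X\phi(f^\flat)\Omega=\phi'(f^\flat)X\Omega$, the limit of the identity is
\[
\la\phi'(f)F,X\Omega\ra=\la\phi(f)F,X\Omega\ra+\la\hat Af,X\Omega\ra.
\]

{\it Step 3. Property $(2)$.} Since $\cP\Omega$ is dense in $\cD$, the limit of (\ref{in2}) says that
\[
\|H^{1/2}(1-T)F^Q\|^2\le\frac1{\sqrt2\,\pi}.
\]
Along a boost orbit in $\R^n$ the phase $\vartheta$ of $T$ increases from $0$ to $n\pi$, and its derivative is $H$. So the left side equals
\[
\sum_n\nu_n(F^Q)\int_0^{n\pi}|1-e^{i\vartheta}|^2d\vartheta=2\pi\sum_nn\,\nu_n(F^Q).
\]

{\it Step 4. Property $(3)$.} The operator $J$ is Hermitian by (\ref{real}). For $X,Y\in\cP$ and $a\ge0$ put
\[
j_{X,Y}(a)=\la e^{iaP}Y^\dagger X\Omega,-iPF^Q\ra,\qquad\text{so that}\qquad j_{X,Y}(0)=\la X\Omega,JY\Omega\ra.
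\]
Since $F^Q$ is boost invariant, the limit of (\ref{in1}) remains true if $e^{\beta_j}$ is replaced by $\ep e^{\beta_j}/2$ in (\ref{TH}). Then $H/\ep\le P$. As $\ep\to0$ and $m\ep\to a$, we have $H/\ep\to P$ and $T^m\to e^{iaP}$ pointwise.

Take $w_m=w(m\ep)$ with a real $w\in C_c^\infty(0,\infty)$, and divide by $\ep$. Dominated convergence gives
\[
\Big|\int_0^\infty w'\,j_{X,X}\,da\Big|\le\la X\Omega,PX\Omega\ra+c_0\|w'\|_2^2\,\|X\Omega\|^2.
\]
The functions $w'$ are dense in the real space $L^2(0,\infty)$. So $j_{X,X}$ is a constant plus a function of $L^2$ norm $O(\|(1+P)^{1/2}X\Omega\|^2)$. The constant vanishes by the Riemann-Lebesgue lemma. By polarization,
\[
\|j_{X,Y}\|_{L^2(0,\infty)}\le\mathrm{const}\,\|(1+P)^{1/2}X\Omega\|\,\|(1+P)^{1/2}Y\Omega\|.
\]
The derivative of $j_{X,Y}$ is $j_{i[P,X],Y}+j_{X,i[P,Y]}$. So Sobolev's inequality bounds $j_{X,Y}(0)$, and shows that $J$ is chiral with $r=3/2$. By continuity $j_{X,Y}(a)=\la X\Omega,J(-a)Y\Omega\ra$. Thus (\ref{L2}) holds for the integral over a half line, and by translation over the whole line. \qed

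\section{Anti-chiral subspace and short distance limit}
The antiunitary involution $(\mathcal R\Xi)(\beta_1,\dots,\beta_n)=\overline{\Xi(-\beta_1,\dots,-\beta_n)}$ exchanges $P$ and $\bar P$. It transforms $\phi(f),\phi'(f)$ into $\phi(\tilde f),\phi'(\tilde f)$, where $\tilde f(\beta)=\overline{f(-\bar\beta)}$. So it preserves (\ref{weak}). The {\it anti-chiral subspace} is $\bar\cV=\mathcal R\cV\mathcal R$. It is defined by bounds in terms of $\bar P$, and Theorem \ref{main} carries over to it.

The anti-chiral currents are $\bar J^b=\pm\mathcal RJ^b\mathcal R$, with the minus sign for $b=2$. By Proposition \ref{unique} (1) we have $\mathcal RF^Q=F^Q$, so $\bar J^3\Omega=i\bar PF^Q$. Hence $[\bar P,J^b]+[P,\bar J^b]=0$, which is the conservation law.

For $a=(a^+,a^-)\in\R^2$ let $O(a)$ be the translate of $O$ by $e^{i(a^+P+a^-\bar P)}$. The vector $a$ is space-like if $a^+a^-<0$. For $O$ of spin $s$ put $O^\ep(a)=\ep^{|s|}O(\ep a)$.

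\begin{theorem}\label{uv}
$(1)$. The operators in $\cV+\bar\cV$ are tempered, mutually local, Poincar\'e covariant Wightman fields on $\cH^{ev}$, with invariant domain $\bigcap_rD((P+\bar P)^r)$. The vacuum is unique and cyclic, and there is a mass gap.

\noindent$(2)$. Let $O_1,\dots,O_l$ have definite spins, with $O_j\in\cV$ for $j\in I$ and $O_j\in\bar\cV$ for $j\notin I$. Then in $\mathcal S'(\R^{2l})$
\[
\lim_{\ep\to0}\la\Omega,O_1^\ep(a_1)\cdots O^\ep_l(a_l)\Omega\ra
=\Big\la\Omega,\prod_{j\in I}O_j(a_j^+,0)\Omega\Big\ra\Big\la\Omega,\prod_{j\notin I}O_j(0,a_j^-)\Omega\Big\ra.
\]
The two factors are chiral and anti-chiral correlation functions of the level one WZW model.
\end{theorem}

\pf (1) All these operators are bounded by powers of $P+\bar P$. Multiplication by $\exp(\pm i(a^+e^\beta+a^-e^{-\beta}))$ preserves $\cE_\pm$ if $a^+\ge0\ge a^-$. So the proof of Lemma \ref{local} applies with $P+\bar P$ in place of $P$, and with wedges in place of half lines. Covariance and the statements on the spectrum are clear. The $J^b(u)$ on the light ray are limits of fields smeared in two dimensions, so the vacuum is cyclic by Theorem \ref{main} (3).

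(2) Put $B=B_{\log\ep}$. Then
\[
O^\ep(a)=B\,O(a^+,\ep^2a^-)B^{-1}\quad(O\in\cV),\qquad O^\ep(a)=B^{-1}O(\ep^2a^+,a^-)B\quad(O\in\bar\cV).
\]
After smearing, $O(a^+,\ep^2a^-)$ converges to $O(a^+,0)$ strongly on $\cC$. The corresponding statement holds for $\bar\cV$.

Suppose first that the test functions have mutually space-like supports. By locality we may move the chiral operators to the left. The correlation function is then $\la\Xi_\ep,B^{-2}\Xi'_\ep\ra$, where $\Xi_\ep$ and $\Xi'_\ep$ converge in norm. Since $B^{-2}$ converges weakly to the projection onto $\Omega$, the formula holds in this case.

The fields $O^\ep$ are bounded by a power of $1+\ep(P+\bar P)$ uniformly in $\ep$, and their translations are generated by $\ep P$ and $\ep\bar P$. So their correlation functions form a bounded set in $\mathcal S'$. Every limit point satisfies the spectrum condition, as does the right side. Both are therefore boundary values of functions holomorphic in the forward tube. They agree on an open set, so they are equal.

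Finally, by Theorem \ref{main} (2) the elements of $\cV$ are normally ordered polynomials in the currents and their derivatives. Their correlation functions on the light ray are determined by (\ref{km}) with $k=1$ and by the positivity of $P$. \qed

\section{Concluding remarks}
The coincidence of characters found in \cite{N} reflects an isomorphism of modules. The affine algebra acts in the massive theory itself, with no limit taken, and it acts irreducibly on the states with an even number of kinks. Since the smeared fields are operators, the expansions of their correlation functions over intermediate particle numbers converge as iterated series. Theorem \ref{exist} (2) also gives a rate in the sum rule for $k$: the terms with $n\ge n_0>2$ contribute at most $(2\sqrt2-2)/(n_0-2)$.

Our chiral subspace is defined by an energy bound, whereas that of \cite{N} is the span of explicit integrals. We have identified the two in spin one. We have not shown that every explicit solution of higher spin lies in $\cV$. Nor have we treated operators of mixed chirality, such as the primary field of weights $(\frac14,\frac14)$. The relations (\ref{km}) hold on states with an odd number of kinks as well. We expect that these form $V(\Lambda_1)$, but we have not proved it.

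\appendix
\section{Vertex operators}
We use the conventions of \cite[Chapter 6]{JM}; see also the list in \cite[Appendix A]{JKKKM}. Put $(y)=\prod_{m\ge0}(1-q^{4m}y)$ and $g_q=(q^2)/(q^4)$. Let
\begin{equation}\label{Rmat}
R(\xi)=\frac1\xi\frac{(q^2\xi^2)(q^4\xi^{-2})}{(q^4\xi^2)(q^2\xi^{-2})}
\begin{pmatrix}1&&&\\&b&c&\\&c&b&\\&&&1\end{pmatrix},\quad
b=\frac{q(1-\xi^2)}{1-q^2\xi^2},\quad c=\frac{(1-q^2)\xi}{1-q^2\xi^2},
\end{equation}
\[
\tau(\xi)=\frac1\xi\frac{(q\xi^2)(q^3\xi^{-2})}{(q\xi^{-2})(q^3\xi^2)}.
\]
Let $V_\xi$ be the evaluation module in the principal gradation. There are unique normalized intertwiners
\begin{align*}
\Phi(\xi)&:\cK_\kappa\to\cK_{1-\kappa}\ot V_\xi,&\Phi^*(\xi)&:\cK_\kappa\ot V_\xi\to\cK_{1-\kappa},\\
\Psi(\xi)&:\cK_\kappa\to V_\xi\ot\cK_{1-\kappa},&\Psi^*(\xi)&:V_\xi\ot\cK_\kappa\to\cK_{1-\kappa}.
\end{align*}
They are formal series in which the coefficient of $\xi^m$ raises $D$ by $m$. The following facts are known.

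\medskip\noindent
(a) We have $\Phi^*_\ep(\xi)=\Phi_{-\ep}(\xi/x)$ and $\Psi_\mu(\xi)=\Psi^*_{-\mu}(\xi/x)$. On $\cK_\kappa$, $\Psi^*_\mu(-\xi)=(-1)^\kappa\mu\Psi^*_\mu(\xi)$.

\medskip\noindent
(b) Consider a product of two operators with arguments $\xi_1,\xi_2$, and put $y=\xi_2^2/\xi_1^2$. Each matrix element is a Laurent polynomial multiplied by
\[
\frac{(q^6y)}{(q^4y)}\ \text{ for }\Phi\Phi,\qquad\frac{(q^3y)}{(qy)}\ \text{ for }\Phi\Psi^*\text{ and }\Psi^*\Phi,\qquad\frac{(y)}{(q^{-2}y)}\ \text{ for }\Psi^*\Psi^*.
\]

\noindent
(c) For these meromorphic functions, with products of like operators regarded as vectors in $V\ot V$,
\begin{align}
\Phi(\xi_2)\Phi(\xi_1)&=\sP R(\xi_1/\xi_2)\,\Phi(\xi_1)\Phi(\xi_2),\label{exI}\\
\Psi^*(\xi_1)\Psi^*(\xi_2)&=-\sP R(\xi_1/\xi_2)\,\Psi^*(\xi_2)\Psi^*(\xi_1),\label{exII}\\
\Phi_\ep(\xi_1)\Psi^*_\mu(\xi_2)&=\tau(\xi_1/\xi_2)\,\Psi^*_\mu(\xi_2)\Phi_\ep(\xi_1).\nonumber
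\end{align}

\noindent
(d) We have $g_q\sum_\ep\Phi^*_\ep(\xi)\Phi_\ep(\xi)=1$ and $g_q\Phi_\ep(\xi)\Phi^*_{\ep'}(\xi)=\delta_{\ep\ep'}$. Near $\xi_1=\xi_2$,
\[
\Psi_\mu(\xi_1)\Psi^*_{\mu'}(\xi_2)=\frac{g_q\delta_{\mu\mu'}}{1-\xi_2^2/\xi_1^2}+\text{regular terms}.
\]

The inner product on $\cK$ is defined by $e_j^\dagger=qt_jf_j$ and $t_j^\dagger=t_j$, with highest weight vectors of norm one. The Gram matrices of monomials in the $f_j$ depend continuously on $q^2$ alone. Their rank is constant for $0<q^2\le1$, and they are positive semidefinite at $q^2=1$ \cite{Kac}. So the inner product is positive definite.

This involution is compatible with the coproduct, and $V_\xi$ is unitary for $|\xi|=1$. So the adjoint of an intertwiner is an intertwiner. By uniqueness, $\Phi_\ep(\xi)^\dagger=\Phi^*_\ep(\xi)$ and $\Psi^*_\mu(\xi)^\dagger=\Psi_\mu(\xi)$ for $|\xi|=1$.

The objects of section 4 are
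\[
\Phi_\ep=g_q^{1/2}\Phi_\ep(1),\qquad Z_\mu(\beta)=\Big(\frac\lambda{\pi^2g_q}\Big)^{1/2}\Psi^*_\mu(-ie^{-i\lambda\beta/\pi}),
\]
\[
\tau_\lambda(\beta)=\tau(-ie^{-i\lambda\beta/\pi}),\qquad\check S_\lambda(\beta)=-\sP R(e^{-i\lambda\beta/\pi}).
\]
By (b), the products of $\Phi$ and $\Phi^*$ in (d) converge, and so do the mixed products on the unit circle. This gives (V1)--(V3). The formula for $p_\lambda'$ follows by comparing periods and poles. The limit $\check S_\lambda\to\check S$ follows from the convergence of the $q$-gamma function to $\Gamma$.

For (V4) it remains to locate the poles of $M_n$. Let $G$ be the formal series $M_n$ divided by $\prod_{j<l}(y_{jl})/(q^{-2}y_{jl})$, where $y_{jl}=\xi_l^2/\xi_j^2$. By (b) and (\ref{exII}), $(1-q^2y_{j,j+1})G$ is a Laurent polynomial matrix applied to the series with $\xi_j$ and $\xi_{j+1}$ exchanged. Reverse the order of all variables in this way. Then the exponents of each $\xi_{j+1}/\xi_j$ in $\prod_{j<l}(1-q^2y_{jl})G$ are bounded from both sides, so this series is a Laurent polynomial. Thus $M_n$ has at most simple poles at $y_{jl}=q^2$, and its other poles lie in $|y_{jl}|\ge q^{-2}$. This is the assertion of (V4).

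\end{document}
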